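\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{\mathrm{id}}

\title{Hofer's metric is not stable under products,\\ with application to spectral estimators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a negative answer to the stabilization problem in Hofer geometry. For every closed symplectic manifold $Q$ of positive dimension, the homomorphism $\phi\mapsto\phi\times\id$ from $\Ham(S^2)$ to $\Ham(S^2\times Q)$ fails to be an isometry, even asymptotically. Up to an additive constant, it contracts an unbounded infinite dimensional abelian subgroup by a factor smaller than one. This subgroup can be supported in an arbitrarily small disk. When $Q$ is a sphere the factor is explicit, and can be brought arbitrarily close to $2/3$. As an application, we show that the Lagrangian spectral estimators of Polterovich and Shelukhin cannot exist without a smallness assumption on the second factor.
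\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed connected symplectic manifold. A smooth function $H$ on $[0,1]\times M$ defines a time dependent vector field by $\iota_{X_t}\omega=-dH_t$. We write $\varphi_H$ for the time-one map of its flow. These maps form the group $\Ham(M)$ of Hamiltonian diffeomorphisms. The length of the flow of $H$ is
\[
\int_0^1\osc H_t\,dt,\qquad \osc H_t:=\max H_t-\min H_t .
\]
The Hofer norm $\norm{\phi}$ is the infimum of this length over all $H$ with $\varphi_H=\phi$. It is non-degenerate \cite{Hof,Pol93,LM}, and defines a bi-invariant metric on $\Ham(M)$.

Let $Q$ be a second closed connected symplectic manifold, always assumed to have positive dimension. The map $\phi\mapsto\phi\times\id_Q$ is called \emph{stabilization}. A Hamiltonian on $M$ is also a Hamiltonian on $M\times Q$, so $\norm{\phi\times\id_Q}\le\norm{\phi}$. The stabilization problem asks whether the extra dimensions ever provide a shorter path.

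\begin{question}\label{q:stab}
Is $\norm{\phi\times\id_Q}=\norm{\phi}$ for all $\phi\in\Ham(M)$?
\end{question}

\subsection{Main theorem}

The known evidence points towards a positive answer. Lower bounds from ordinary Hamiltonian Floer theory behave well under products, by the K\"unneth formula; see \cite{EP,Ush}. On surfaces there are much finer lower bounds, coming from periodic Floer homology and from Lagrangian links. They led to the proof of the simplicity conjecture and to infinite dimensional flats in $\Ham(S^2)$ \cite{CHS,CHMSS,PS}. Building on work of Mak and Smith \cite{MS}, Polterovich and Shelukhin \cite{PS} showed that their flats stay isometric, in the universal cover, after stabilization by a sufficiently small sphere. Alizadeh \cite{Al} used these stabilized invariants to study the $C^0$-topology and the Hofer geometry of four dimensional polydisks. To our knowledge, no counterexample to Question \ref{q:stab} was known.

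We show that for $M=S^2$ the answer is negative, whatever $Q$ is. Let $S^2(a)$ be the sphere of area $a$, and put $S^2=S^2(1)$. Let $x\colon S^2\to[0,1]$ be the height function, normalized so that the cap $D(d):=\{x\le d\}$ has area $d$. For a function $h$ on $[0,1]$ we abbreviate $\varphi_{h(x)}$ to $\varphi_h$.

\begin{theorem}[Main theorem]\label{t:main}
Let $Q$ be a closed connected symplectic manifold of positive dimension. For every sufficiently large integer $k$ there are constants $d\in(\frac1{k+1},\frac1k)$, $\kappa<1$ and $K$ such that all $h\in C_c^\infty(\frac1{k+1},d)$ satisfy
\[
\norm{\varphi_h}\ge\frac{\osc h}{k}
\qquad\text{and}\qquad
\norm{\varphi_h\times\id_Q}\le\kappa\,\frac{\osc h}{k}+K .
\]
In particular, for each such $h\neq0$,
\[
\lim_{t\to\infty}\frac{\norm{\varphi_{th}\times\id_Q}}{t}<\lim_{t\to\infty}\frac{\norm{\varphi_{th}}}{t}.
\]
\end{theorem}

The first inequality follows from \cite{PS,CHMSS}; the second is the new one. The maps $\varphi_h$ are supported in $D(1/k)$. Hence every $C^0$-neighborhood of the identity contains counterexamples.

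In dimension four we obtain an explicit factor, at almost every small scale.

\begin{theorem}[Dimension four]\label{t:four}
Let $k\ge2$ and $m\ge3$ be integers, $B\in(\frac1{k+1},\frac1k)$ and $b>mB$. Assume that $(1-2B)/(b-2B)$ is irrational, and put
\[
\kappa_0:=\frac{k(b-2B)}{k(b-2B)+(m-2)(1-kB)}<1 .
\]
For every $\kappa>\kappa_0$ there are an open interval $I\ni B$ and a constant $K$ such that
\[
\norm{\varphi_h\times\id_{S^2(b)}}\le\kappa\norm{\varphi_h}+K
\qquad\text{for all }h\in C_c^\infty(I).
\]
\end{theorem}

For $b\ne1$ the irrationality assumption excludes only countably many values of $B$. For every $b>1$, any factor larger than $4/5$ is achieved, and the factor approaches $2/3$ as $b\downarrow1$ or $b\to\infty$; see \S\ref{s:flats}.

We do not know the optimal factor, nor whether stabilization is always a quasi-isometric embedding. Our results also leave open the simplicity question for the four dimensional ball.

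\subsection{Outline of the proof}

We use a principle that goes back to Sikorav \cite{Sik}. Write an autonomous Hamiltonian as a sum of Poisson commuting pieces, and move each piece by a Hamiltonian diffeomorphism. If the moved pieces still commute, the flow changes by a bounded amount in Hofer's metric.

Suppose that $h$ is supported in a cap whose area is slightly larger than $\frac1{k+1}$. The sphere has room for $k$ disjoint copies of this cap, and no more. This gives the growth rate $\osc h/k$, which is optimal on $S^2$. But almost enough area for one more cap is left unused. In $S^2\times Q$ we exploit this area in two ways.

First, let $W\subset Q$ have $k+1$ Hamiltonian images with no common point. Over each point of $Q$ at least one of the $k+1$ caps is absent, and it can lend area to the others. This gives $k+1$ disjoint copies of the product of the cap with $W$ (\S\ref{s:pack}). The construction uses the lifting step of symplectic folding \cite{LM}. Its closest predecessor is the displacement construction for product tori of Hind and Kerman \cite[Theorem 1.10]{HK}.

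Second, over a suitable open set $V\subset Q$ we exchange the coordinate of $S^2$ with a Darboux coordinate of $Q$. This moves the corresponding pieces of the Hamiltonian into the unused area, where they cost nothing (\S\ref{s:exchange}). For large $k$ we can take $W=Q\setminus V$. The two estimates then combine to give Theorem \ref{t:main}.

For Theorem \ref{t:four} we move pieces by symmetric probes \cite{ABM,Br}. On $S^2\times S^2(b)$ these generate a billiard, found by Brendel and Kim \cite{BK} and used by Schmitz \cite{Sch} to disprove Lagrangian Poincar\'e recurrence in dimension four. We average along this billiard, in the spirit of Polterovich's ergodic shortening of Hamiltonian loops \cite{Pol99}.

\subsection{Lagrangian spectral estimators}

For $k\ge2$ and $\frac1{k+1}<B<\frac12$, put $C=(1-2B)/(k-1)$. Let $l_{k,B}\subset S^2$ be the union of the circles $\{x=B+jC\}$ for $0\le j<k$. Polterovich and Shelukhin attach a spectral estimator on $S^2\times S^2(b)$ to the product of $l_{k,B}$ with an equator. They assume that the parameters are rational and that $b/2<B-C$; see \cite{PS} and \cite[\S7]{Al}.

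The inequality $b/2<B-C$ forces $B>b/2$, so on a fixed product the disks of the link cannot shrink. On surfaces, the applications to simplicity depend on letting them shrink. One might hope that the restriction comes only from the construction. We show that it cannot be dropped, for any choice of the second factor.

\begin{theorem}[Non-existence of estimators]\label{t:noest}
Let $Q$ and $k,d$ be as in Theorem \ref{t:main} and $B\in(\frac1{k+1},d)$, or let $Q=S^2(b)$ and $k,B$ be as in Theorem \ref{t:four}. Then no functional $c\colon C^\infty([0,1]\times S^2\times Q)\to\mathbb R$ has all of the following properties.
\begin{itemize}
\item (Hofer--Lipschitz) $|c(G)-c(H)|\le\int_0^1\max|G_t-H_t|\,dt$.
\item (Independence of Hamiltonian) If $H$ has mean zero, then $c(H)$ depends only on the class of its flow in $\widetilde{\Ham}(S^2\times Q)$.
\item (Control) $c(f(x))=\frac1k\sum_{j=0}^{k-1}f(B+jC)$ for all $f\in C^\infty([0,1])$.
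\end{itemize}
\end{theorem}

The last property follows from Lagrangian control on $l_{k,B}\times L$, for any Lagrangian $L\subset Q$.

\subsection{Applications}

In \S\ref{s:flats} we show that the flat of Polterovich and Shelukhin is no longer isometric after stabilization by any sphere of area larger than one. In \S\ref{s:lag} we show that a circle with exactly $k$ disjoint copies in $S^2$ can acquire one more after multiplication by any given closed Lagrangian, even a non-displaceable one.

\section{Hofer geometry of commuting Hamiltonians}

All our upper bounds hold in the universal cover.

\begin{definition}
For a smooth function $F$ on a closed symplectic manifold, let $N(F)$ be the infimum of the lengths of Hamiltonian paths that are homotopic, with fixed endpoints, to $\{\varphi_{tF}\}_{t\in[0,1]}$.
\end{definition}

Thus $N(F)$ is the Hofer pseudo-norm of the class $\widetilde\varphi_F\in\widetilde{\Ham}$. This pseudo-norm is symmetric, subadditive and conjugation invariant. Consequently
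\[
\norm{\varphi_F}\le N(F)=N(-F)\le\osc F ,
\]
and $N(F+G)\le N(F)+N(G)$ whenever $\{F,G\}=0$. The following lemma is the form of Sikorav's principle that we need.

\begin{lemma}[Rearrangement lemma]\label{l:rearr}
Let $g_1,\dots,g_r$ be Hamiltonian diffeomorphisms. There is a constant $K$ with the following property. Suppose that $F_1,\dots,F_r$ Poisson commute, and that the functions $F_i':=F_i\circ g_i^{-1}$ Poisson commute. Then
\[
N\Big(\sum F_i\Big)\le N\Big(\sum F_i'\Big)+K .
\]
In particular, if the $F_i'$ have disjoint supports and take values in an interval $[\alpha,\beta]$ containing $0$, then $N(\sum F_i)\le\beta-\alpha+K$.
\end{lemma}

\begin{proof}
Choose lifts $\widetilde g_i$ to the universal cover. The two sums generate
\[
\prod_i\widetilde\varphi_{F_i}
\qquad\text{and}\qquad
\prod_i\widetilde g_i\,\widetilde\varphi_{F_i}\,\widetilde g_i^{-1}.
\]
By bi-invariance, the distance between these elements is at most $K:=2\sum\norm{\widetilde g_i}$. In the special case, $\sum F_i'$ takes values in $[\alpha,\beta]$.
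\end{proof}

Below, $K$ denotes a constant that may change from line to line, but never depends on $h$. We use two standard facts about $S^2$. Smooth closed disks of equal area are related by a Hamiltonian diffeomorphism. An open disk of area larger than $jd$ contains $j$ disjoint closed disks of area $d$.

The only input from Floer theory is the next theorem. The functions $\mu_{k,B}$ are the homogenized spectral invariants of the links $l_{k,B}$.

\begin{theorem}[\cite{PS,CHMSS}]\label{t:link}
Let $k\ge2$ and let $B\in(\frac1{k+1},\frac12)$ be rational. There is a function $\mu_{k,B}\colon\Ham(S^2)\to\mathbb R$ such that every mean zero Hamiltonian $G$ satisfies
\[
\int_0^1\min G_t\,dt\le\mu_{k,B}(\varphi_G)\le\int_0^1\max G_t\,dt ,
\]
and every $f\in C^\infty([0,1])$ satisfies
\[
\mu_{k,B}(\varphi_f)=\frac1k\sum_{j=0}^{k-1}f(B+jC)-\int_0^1f .
\]
\end{theorem}

\begin{lemma}\label{l:lower}
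If $k\ge2$ and $h\in C_c^\infty(\frac1{k+1},\frac1k)$, then $\norm{\varphi_h}\ge\osc h/k$.
\end{lemma}

\begin{proof}
Let $B\in(\frac1{k+1},\frac1k)$ be rational. The number $B+C=\frac{1+(k-3)B}{k-1}$ is larger than $\frac1k$. Hence only the first circle of $l_{k,B}$ can meet the support of $h(x)$, and $\mu_{k,B}(\varphi_h)=h(B)/k-\int h$. If $B'$ is a second such number, Theorem \ref{t:link} gives
\[
\frac{h(B)-h(B')}{k}=\mu_{k,B}(\varphi_h)-\mu_{k,B'}(\varphi_h)\le\norm{\varphi_h}.
\]
Take the supremum over $B$ and $B'$.
\end{proof}

\section{Packing one more cap}\label{s:pack}

\begin{lemma}[Packing lemma]\label{l:pack}
Let $W_0,\dots,W_k\subset Q$ be compact sets with $W_0\cap\dots\cap W_k=\emptyset$. Then there are $d>\frac1{k+1}$ and $g_0,\dots,g_k\in\Ham(S^2\times Q)$ such that the sets $g_i(D(d)\times W_i)$ are pairwise disjoint.
\end{lemma}

\begin{proof}
Put $\delta=\frac1{k+1}$. The complements of the $W_i$ cover $Q$. So there is a smooth partition of unity $\rho_0,\dots,\rho_k$ such that $\rho_i$ vanishes on an open neighborhood $U_i$ of $W_i$. For $0<\epsilon<\delta/k$, define functions on $Q$ by
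\[
a_i:=\delta+\epsilon\big(1-(k+1)\rho_i\big),\qquad s_i:=a_0+\dots+a_{i-1}.
\]
The $a_i$ are positive and add up to $1$. Hence $0=s_0<s_1<\dots<s_{k+1}=1$, and the sets
\[
R_i:=\{(p,q)\in S^2\times Q:\ s_i(q)<x(p)<s_{i+1}(q)\},\qquad 0\le i\le k,
\]
are pairwise disjoint. On $U_i$ we have $s_{i+1}-s_i=\delta+\epsilon$. The Hamiltonian vector field of $s_i$ is $\epsilon$ times a fixed vector field. We fix $\epsilon$ so small that, for every $i$, its flow keeps $W_i$ inside $U_i$ for all times in $[-1,1]$.

Identify the complement of a closed meridian in $S^2$ with the square $(0,1)^2$, with coordinates $(x,\theta)$ and area form $dx\wedge d\theta$. Choose a closed rectangle
\[
E\subset(0,\delta+\epsilon)\times(0,1)
\]
of area larger than $\delta$. The Hamiltonian $-\theta s_i(q)$ on $(0,1)^2\times Q$ conserves both $\theta$ and $s_i$. Its flow is
\[
(x,\theta,q)\longmapsto\big(x+ts_i(q),\ \theta,\ \varphi_{-t\theta s_i}(q)\big).
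\]
For an initial point in $E\times W_i$ and $t\in[0,1]$, we have
\[
0<x+ts_i(q)<s_i(q)+\delta+\epsilon=s_{i+1}(q)\le1 .
\]
So these trajectories fill a compact subset of $(0,1)^2\times Q$. Cut off the Hamiltonian outside a neighborhood of this subset, and let $e_i\in\Ham(S^2\times Q)$ be its time-one map.

Let $(x',\theta,q')$ be the image under $e_i$ of $(x,\theta,q)\in E\times W_i$. Then $q'\in U_i$ and $x'=x+s_i(q')$. Therefore
\[
s_i(q')<x'<s_i(q')+\delta+\epsilon=s_{i+1}(q').
\]
This proves that $e_i(E\times W_i)\subset R_i$. Finally, choose $d$ strictly between $\delta$ and the area of $E$, and $e\in\Ham(S^2)$ with $e(D(d))\subset E$. Put $g_i=e_i\circ(e\times\id)$.
\end{proof}

\section{Using the leftover area}\label{s:exchange}

Let $\dim Q=2n$. Fix a Darboux polydisk
\[
P=\{y_1<r,\dots,y_n<r\}\subset Q,\qquad y_i=\pi|z_i|^2 ,
\]
and write $y'=(y_2,\dots,y_n)$. For $n=1$ the variable $y'$ is absent. A compactly supported function on $P$ is extended by zero to $Q$.

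\begin{lemma}[Exchange lemma]\label{l:swap}
Let $r\le a$, and let $x\colon S^2(a)\to[0,a]$ be the normalized height function. Let $A$ be a compact subset of
\[
\{(x,y_1,y')\in[0,r)^{n+1}:\ x+y_1<r\}.
\]
There is $g\in\Ham(S^2(a)\times Q)$ such that, for every smooth function $F(x,y_1,y')$ supported in $A$, we have $F\circ g^{-1}=F(y_1,x,y')$.
\end{lemma}

\begin{proof}
Identify $\{x<a\}$ with a round disk in $\mathbb C$, so that $x=\pi|z_0|^2$. The unitary map $(z_0,z_1)\mapsto(z_1,-z_0)$ is the time-one map of a quadratic Hamiltonian $\Lambda$. This Hamiltonian commutes with $x+y_1$ and with $y'$. Multiply it by a function $\beta(x+y_1,y')$ that has compact support in $[0,r)^n$ and equals one near $A$. The flow of $\beta\Lambda$ conserves $x+y_1$ and $y'$. Where $\beta$ is locally equal to one, it is the flow of $\Lambda$. Let $g$ be its time-one map.
\end{proof}

Now return to $S^2=S^2(1)$, and assume that $r\le1$. Let $k$ be so large that $\delta:=\frac1{k+1}\le r/16$, and put $J:=\lfloor r/(2\delta)\rfloor$. For $0\le j<J$ choose a smooth function $\chi_j\colon\mathbb R\to[0,1]$ such that
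\[
\chi_j=1\ \text{ on }\big[(j+\tfrac15)\delta,(j+\tfrac45)\delta\big],
\qquad
\operatorname{supp}\chi_j\subset\big[(j+\tfrac1{10})\delta,(j+\tfrac9{10})\delta\big].
\]
These functions have disjoint supports. Choose also a function $\zeta(y')$ with values in $[0,1]$ and compact support in $[0,r)^{n-1}$, equal to one on $[0,r/2]^{n-1}$. Given $h$, define
\[
H:=h(x),\qquad G_j:=h(x)\chi_j(y_1)\zeta(y').
\]
These functions on $S^2\times Q$ Poisson commute. The next lemma says that adding $G_j/k$ to $H$ is free.

\begin{lemma}\label{l:free}
Let $\delta<d<\delta(1+\frac1{10k})$. For all $h\in C_c^\infty(\delta,d)$ and $0\le j<J$,
\[
N\Big(H+\frac1kG_j\Big)\le\frac{\osc h}{k}+K .
\]
\end{lemma}

\begin{proof}
On the support of $G_j$ we have $x+y_1\le d+J\delta<r$. By Lemma \ref{l:swap}, a Hamiltonian diffeomorphism independent of $h$ carries $G_j$ to $\chi_j(x)h(y_1)\zeta(y')$. This function is supported in $A_j\times Q$, where
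\[
A_j:=\{(j+\tfrac1{10})\delta\le x\le(j+\tfrac9{10})\delta\}\subset S^2 .
\]
The complement of $A_j$ consists of two open disks, of areas $(j+\frac1{10})\delta$ and $(k-j+\frac1{10})\delta$. By the choice of $d$, they contain $j$ and $k-j$ disjoint closed disks of area $d$, respectively. Thus $D(d)$ has $k$ disjoint Hamiltonian images in $S^2\setminus A_j$.

Write $H+G_j/k$ as the sum of $G_j/k$ and $k$ copies of $H/k$. We have just moved these $k+1$ functions to functions with disjoint supports. All of them take values between $\min h/k\le0$ and $\max h/k\ge0$. Apply Lemma \ref{l:rearr}.
\end{proof}

Let $V\subset P$ be the open set on which $y_2,\dots,y_n<r/2$ and
\[
y_1\in\bigcup_{0\le j<J}\big((j+\tfrac15)\delta,(j+\tfrac45)\delta\big).
\]
On $V$ we have $\sum_j\chi_j(y_1)\zeta(y')=1$. Although $V$ depends on $k$, the number of its copies needed to cover $Q$ does not.

\begin{lemma}[Covering lemma]\label{l:cover}
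If $k$ is sufficiently large, then $Q$ is covered by $k+1$ Hamiltonian images of $V$.
\end{lemma}

\begin{proof}
Let $\theta_1\in\mathbb R/\mathbb Z$ be the angle conjugate to $y_1$. Consider the open set
\[
U:=\big\{\tfrac r8<y_1<\tfrac r4,\ \ \tfrac14<\theta_1<\tfrac34,\ \ y_2,\dots,y_n<\tfrac r2\big\},
\]
which does not depend on $k$. The group $\Ham(Q)$ acts transitively on the compact manifold $Q$. Hence finitely many Hamiltonian images of $U$, say $N_0$, cover $Q$.

Cutting off the locally defined Hamiltonian $-\theta_1$, we obtain $\tau\in\Ham(Q)$ that acts on $U$ by adding $\delta/2$ to $y_1$ and leaving $y'$ unchanged. For every real $y_1$, at least one of the numbers $y_1/\delta$ and $y_1/\delta+\frac12$ has fractional part in $(\frac15,\frac45)$. Moreover $\frac r4+\frac\delta2<J\delta$. It follows that $U\subset V\cup\tau^{-1}(V)$. So $2N_0$ images of $V$ cover $Q$, and it suffices to take $k+1\ge2N_0$.
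\end{proof}

\section{Contraction under stabilization}

We prove Theorem \ref{t:main} in a slightly stronger form.

\begin{theorem}[Main theorem]\label{t:mainN}
For every sufficiently large $k$ there are $d\in(\frac1{k+1},\frac1k)$, $\kappa<1$ and $K$ such that, for all $h\in C_c^\infty(\frac1{k+1},d)$, the function $H=h(x)$ on $S^2\times Q$ satisfies
\[
N(H)\le\kappa\,\frac{\osc h}{k}+K .
\]
\end{theorem}

\begin{proof}
Keep the notation of \S\ref{s:exchange}, with $k$ as in Lemma \ref{l:cover}. Put $W:=Q\setminus V$. By that lemma, $W$ has $k+1$ Hamiltonian images with empty intersection. By Lemma \ref{l:pack}, there is $d>\delta$ such that $D(d)\times W$ has $k+1$ pairwise disjoint Hamiltonian images. We decrease $d$ so that $d<\delta(1+\frac1{10k})$, which also gives $d<\frac1k$.

Let $h\in C_c^\infty(\delta,d)$. The remainder
\[
R:=H-\sum_{j=0}^{J-1}G_j=h(x)\Big(1-\sum_{j=0}^{J-1}\chi_j(y_1)\zeta(y')\Big)
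\]
is supported in $D(d)\times W$, and takes values in $[\min h,\max h]$. Write $R/k$ as a sum of $k+1$ equal functions, and move them to disjoint positions. Lemma \ref{l:rearr} gives
\begin{equation}\label{e:rem}
N\Big(\frac1kR\Big)\le\frac{\osc h}{k(k+1)}+K .
\end{equation}
Now consider the identity
\[
\Big(J+\frac1k\Big)H=\sum_{j=0}^{J-1}\Big(H+\frac1kG_j\Big)+\frac1kR .
\]
The summands on the right Poisson commute. By Lemma \ref{l:free} and \eqref{e:rem},
\[
N\Big(\Big(J+\frac1k\Big)H\Big)\le\Big(J+\frac1{k+1}\Big)\frac{\osc h}{k}+K .
\]
Replacing $h$ by $h/(J+\frac1k)$ proves the theorem, with
\[
\kappa=\frac{J+\frac1{k+1}}{J+\frac1k}<1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
The first inequality is Lemma \ref{l:lower}. The second follows from Theorem \ref{t:mainN}, because $\norm{\varphi_h\times\id_Q}\le N(H)$. The two limits exist by subadditivity. Applying the inequalities to $th$ shows that the limit on $S^2\times Q$ is at most $\kappa\osc h/k$, and that the limit on $S^2$ is at least $\osc h/k$.
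\end{proof}

\section{The contraction factor in dimension four}

Let $(x,y)$ be the moment map of $S^2(a)\times S^2(b)$, with image $\Delta=[0,a]\times[0,b]$. We regard functions on $\Delta$ as Hamiltonians. Any two of them Poisson commute.

Call an injective affine map $T$, from a relatively open subset of $\Delta$ to $\Delta$, a \emph{move} if it has the following property. For every compact subset $A$ of its domain there is a Hamiltonian diffeomorphism $g$ such that $F\circ g^{-1}=F\circ T^{-1}$ for all smooth functions $F$ on $\Delta$ supported in $A$. Compositions and inverses of moves are moves. The flips $(x,y)\mapsto(a-x,y)$ and $(x,y)\mapsto(x,b-y)$ are moves, realized by half-turns of the factors. If $a>b$, then Lemma \ref{l:swap} shows that the exchange $(x,y)\mapsto(y,x)$ is a move on $\{x+y<b\}$.

The next lemma is a special case of the symmetric probe construction \cite{ABM,Br,BK}. We include the short proof.

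\begin{lemma}\label{l:moves}
If $a>b$, the following maps are moves:
\begin{align*}
T_1(x,y)&=(x+b-2y,\ y) &&\text{on }\{0<x-y<a-b\},\\
T_2(x,y)&=(x+a-b,\ y) &&\text{on }\{y<x<b-y\}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\theta$ and $\vartheta$ be the angles conjugate to $x$ and $y$. The formula
\[
(x,\theta,y,\vartheta)\longmapsto(x-y,\ \theta,\ y,\ \vartheta+\theta)
\]
defines a symplectomorphism from $\{0<x-y<a-b\}$ onto $(0,a-b)\times S^1\times S^2(b)$. On the target, take the Hamiltonian of a half-turn of $S^2(b)$ about a horizontal axis, and cut it off by a function of the first coordinate. Its flow conserves $x-y$. Where the cutoff is locally one, its time-one map sends $y$ to $b-y$. Thus $(x,y)\mapsto(x+b-2y,b-y)$ is a move. Composing it with the flip of $y$ gives $T_1$.

The map $T_2$ is the following composition of exchanges and flips:
\[
(x,y)\mapsto(y,x)\mapsto(y,b-x)\mapsto(b-x,y)\mapsto(a-b+x,y).
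\]
The two exchanges are allowed when $x+y<b$ and $y<x$, respectively.
\end{proof}

\begin{lemma}[Transfer lemma]\label{l:transfer}
Let $0<2B<\min(a,b)$, and assume that $(a-2B)/(b-2B)$ is irrational. Let $u\in C_c^\infty(B,a-B)$ and $v\in C_c^\infty(B,b-B)$ have equal integrals. For every $\epsilon>0$ there are $\sigma>0$ and $K$ such that all $h\in C_c^\infty(B-\sigma,B+\sigma)$ satisfy
\[
N\big(h(x)v(y)-u(x)h(y)\big)\le\epsilon\max|h|+K .
\]
\end{lemma}

\begin{proof}
The statement is symmetric in the two factors, so we may assume that $a>b$. For small $\sigma$, the exchange carries $h(x)v(y)$ to $v(x)h(y)$. By Lemma \ref{l:rearr}, it suffices to estimate $N(w(x)h(y))$, where $w:=v-u$. This function has compact support in $(B,a-B)$ and integral zero.

Glue the endpoints of $[B,a-B]$ to a single point $o$, obtaining a circle of length $a-2B$. Let $R$ be the rotation of this circle by $b-2B$. It is an irrational rotation. Put $p:=R^{-1}(o)=a-b+B$. Then
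\[
R(x)=x+b-2B\ \text{ on }(B,p),\qquad R(x)=x-a+b\ \text{ on }(p,a-B).
\]
These are the restrictions of $T_1$ and $T_2^{-1}$ to the line $y=B$.

We claim that there is a smooth function $f$ on the circle, vanishing near $o$ and $p$, such that
\begin{equation}\label{e:cob}
\max|w-f+f\circ R^{-1}|<\epsilon/4 .
\end{equation}
Let $\nu$ be a finite signed measure on $(B,a-B)$ that annihilates all these functions $f-f\circ R^{-1}$. By the Hahn--Banach theorem in $C_0(B,a-B)$, it suffices to show that $\nu$ annihilates $w$.

We have $\nu(E)=\nu(R(E))$ for every Borel set $E$ avoiding $o$ and $p$. Let $z\neq o$. If $z=R^{-j}(o)$ with $j\ge1$, then the points $R^{-1}(z),R^{-2}(z),\dots$ avoid $o$ and $p$. Otherwise the points $z,R(z),\dots$ avoid them. In both cases infinitely many distinct points have the same mass as $z$, so this mass is zero. Hence $\nu$ has no atoms, and is an $R$-invariant measure on the whole circle. It is therefore a multiple of Lebesgue measure, and it annihilates $w$. This proves the claim.

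Write $f=f_1+f_2$, with $f_1$ supported in $(B,p)$ and $f_2$ in $(p,a-B)$. For small $\sigma$, we can apply $T_1$ to $f_1(x)h(y)$ and $T_2^{-1}$ to $f_2(x)h(y)$, using diffeomorphisms independent of $h$. Leave $(w-f)(x)h(y)$ in place. The sum of the three resulting functions is
\[
\big(w(x)-f(x)+f_1(x-b+2y)+f_2(x+a-b)\big)\,h(y).
\]
For $y=B$, the first factor is the function in \eqref{e:cob}. So its absolute value is less than $\epsilon/2$ for $|y-B|<\sigma$, if $\sigma$ is small. The sum then has oscillation at most $\epsilon\max|h|$, and Lemma \ref{l:rearr} completes the proof.
\end{proof}

\begin{theorem}[Dimension four]\label{t:fourN}
Under the assumptions of Theorem \ref{t:four}, for every $\kappa>\kappa_0$ there are an open interval $I$ with $B\in I\subset(\frac1{k+1},\frac1k)$ and a constant $K$ with the following property. For all $h\in C_c^\infty(I)$, the function $H=h(x)$ on $S^2\times S^2(b)$ satisfies
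\[
N(H)\le\kappa\,\frac{\osc h}{k}+K .
\]
\end{theorem}

Together with Lemma \ref{l:lower}, this implies Theorem \ref{t:four}.

\begin{proof}
Let $e:=1-kB$ be the leftover area, so that $0<e<B$. Put
\[
\lambda:=\frac{me}{k(b-2B)+(m-2)e}.
\]
We have $0<\lambda<1$, because $k(b-2B)>2B>2e$. A direct computation gives
\begin{equation}\label{e:balance}
\frac{1-\lambda}{k}+\frac{2\lambda}{km}=\frac{\kappa_0}{k}=\frac{\lambda(b-2B)}{me}.
\end{equation}
Choose $\rho>0$ and $\epsilon>0$ so small that
\[
m(B+2\rho)<b,\qquad k\rho<e,\qquad \kappa_0\frac{e}{e-k\rho}+k\epsilon<\kappa .
\]

Let $\chi(y)$ be a smooth function with values in $[0,1]$, equal to one for $y\le B+\rho$ and to zero for $y\ge B+2\rho$. Put
\[
v(y):=1-\chi(y)-\chi(b-y).
\]
Then $v\ge0$ has compact support in $(B,b-B)$, and $\int v<b-2B$. The interval
\[
Y:=\big(B+\rho,\ 1-(k-1)(B+\rho)\big)\subset(B,1-B)
\]
has length $e-k\rho$. So there is $u\in C_c^\infty(Y)$ with
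\[
\int u=\int v,\qquad 0\le u\le\frac{b-2B}{e-k\rho}.
\]
Apply Lemma \ref{l:transfer} with $a=1$. Take $\sigma<\rho$ so small that its conclusion holds and $I:=(B-\sigma,B+\sigma)$ lies in $(\frac1{k+1},\frac1k)$.

For $h\in C_c^\infty(I)$, define
\[
H':=(1-\lambda)h(x)+2\lambda h(x)\chi(y)+\lambda u(x)h(y).
\]
Then
\[
H-H'=\lambda h(x)\big(\chi(b-y)-\chi(y)\big)+\lambda\big(h(x)v(y)-u(x)h(y)\big).
\]
The first summand has bounded $N$, by Lemma \ref{l:rearr} and the flip of $y$. The second is controlled by Lemma \ref{l:transfer}, applied to $\lambda h$. Since $\max|h|\le\osc h$, we get
\begin{equation}\label{e:prime}
N(H)\le N(H')+\epsilon\osc h+K .
\end{equation}

It remains to spread out $H'$. The complement of the annulus $\{x\in Y\}$ in $S^2$ consists of two caps, of areas $B+\rho$ and $(k-1)(B+\rho)$. Choose $p_1,\dots,p_k\in\Ham(S^2)$ that carry $D(B+\sigma)$ to disjoint disks in this complement. Choose $q_1,\dots,q_m\in\Ham(S^2(b))$ that carry $\{y\le B+2\rho\}$ to disjoint disks. Put $x_i:=x\circ p_i^{-1}$ and $y_j:=y\circ q_j^{-1}$.

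Split the three terms of $H'$ into $k$, $km$ and $m$ equal parts, respectively. Move these parts by $p_i\times\id$, $p_i\times q_j$ and $\id\times q_j$. Their sum becomes
\[
H'':=\frac{1-\lambda}{k}\sum_ih(x_i)+\frac{2\lambda}{km}\sum_{i,j}h(x_i)\chi(y_j)+\frac{\lambda}{m}\sum_ju(x)h(y_j).
\]
All its summands Poisson commute. Indeed, on the first sphere the functions $h(x_1),\dots,h(x_k),u(x)$ have disjoint supports. On the second sphere, any two of the functions involved either have disjoint supports or are functions of the same $y_j$.

At each point, $H''$ is a value of $h$ multiplied by a non-negative coefficient. By \eqref{e:balance}, this coefficient is at most $\kappa_0/k$ over the support of each $h(x_i)$, and at most $\frac{\kappa_0}{k}\frac{e}{e-k\rho}$ over the support of $u(x)$. Since $\min h\le0\le\max h$, Lemma \ref{l:rearr} gives
\[
N(H')\le\osc H''+K\le\frac{\kappa_0}{k}\,\frac{e}{e-k\rho}\,\osc h+K .
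\]
Combine this with \eqref{e:prime} and the choice of $\rho$ and $\epsilon$.
\end{proof}

\section{Lagrangian spectral estimators}

\begin{proof}[Proof of Theorem \ref{t:noest}]
In both cases, Theorem \ref{t:mainN} or Theorem \ref{t:fourN} provides $\kappa<1$, a constant $K$ and an open interval $I$ with $B\in I\subset(\frac1{k+1},\frac1k)$ such that
\[
N(h(x))\le\kappa\,\frac{\osc h}{k}+K\qquad\text{for all }h\in C_c^\infty(I).
\]
Choose $h\in C_c^\infty(I)$ with $0\le h\le1$, $h(B)=1$ and $\bar h:=\int_0^1h<(1-\kappa)/k$.

Suppose that $c$ exists. For $t>0$, put $F:=t(h(x)-\bar h)$. This Hamiltonian has mean zero. As in the proof of Lemma \ref{l:lower}, the control property gives
\[
c(0)=0,\qquad c(F)=t\Big(\frac1k-\bar h\Big).
\]
Let $G$ be any mean zero Hamiltonian whose flow is homotopic to that of $F$ with fixed endpoints. The other two properties give
\[
c(F)=c(G)\le\int_0^1\max|G_s|\,ds\le\int_0^1\osc G_s\,ds .
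\]
Taking the infimum over $G$, we obtain
\[
t\Big(\frac1k-\bar h\Big)\le N(F)\le\frac{\kappa t}{k}+K .
\]
This is false for large $t$.
\end{proof}

\section{Applications}

\subsection{Infinite dimensional flats}\label{s:flats}

For $h\in C_c^\infty(\frac13,\frac12)$, let $\Phi(h)\in\Ham(S^2)$ be generated by $h(x)+h(1-x)$. Theorem \ref{t:link} with $k=2$ gives $\norm{\Phi(h)}=\osc h$. This is the flat of \cite{PS}, written for the oscillation norm. Its stabilizations by small spheres and small disks are the flats in dimension four of \cite{PS,Al}.

\begin{corollary}
Let $b>1$. Put $s:=3b-2$, and let $s_-$ be the largest integer strictly smaller than $s$. For every
\[
\kappa>\kappa(b):=\frac{2s}{2s+s_-}
\]
there are a nonempty open interval $I\subset(\frac13,\frac12)$ and a constant $K$ such that
\[
\norm{\Phi(h)\times\id_{S^2(b)}}\le\kappa\norm{\Phi(h)}+K\qquad\text{for all }h\in C_c^\infty(I).
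\]
We have $\kappa(b)\le\frac45$ for all $b>1$, and $\kappa(b)\to\frac23$ as $b\downarrow1$ or $b\to\infty$.
\end{corollary}

\begin{proof}
Take $k=2$ and $m=s_-+2$, so that $3\le m<3b$. If $B>\frac13$ is close to $\frac13$, then $mB<b$. Since $b\ne1$, we can let $B$ decrease to $\frac13$ through values satisfying the irrationality assumption. The constant $\kappa_0$ then tends to $\kappa(b)$. Fix such a $B$ with $\kappa_0<\kappa$. By Lemma \ref{l:rearr}, the flip of $x$ and Theorem \ref{t:fourN},
\[
N\big(h(x)+h(1-x)\big)\le N\big(2h(x)\big)+K\le\kappa\osc h+K .
\]
The last assertions hold because $s_-\ge s/2$ for $s>1$, and $s_-/s\to1$ in both limits.
\end{proof}

\subsection{Lagrangian packings}\label{s:lag}

A circle in $S^2$ that bounds a disk of area $B\in(\frac1{k+1},\frac1k)$ has $k$ pairwise disjoint Hamiltonian images, and no more. Polterovich and Shelukhin \cite{PS} proved that this bound survives multiplication by the equator of a sphere that is small enough in terms of $B$. For even $k$, Hind and Kerman \cite{HK} showed, with explicit constants, that the analogous bound in a polydisk fails when the second factor is larger. Lemma \ref{l:pack} shows that, qualitatively, it fails for every second factor.

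\begin{corollary}
Let $L\subset Q$ be a closed Lagrangian submanifold and let $k\ge2$. There is $d>\frac1{k+1}$ such that, for all $B\in(0,d]$, the Lagrangian $\{x=B\}\times L$ has $k+1$ pairwise disjoint Hamiltonian images in $S^2\times Q$.
\end{corollary}

\begin{proof}
Put $W_0=L$, and let $W_1$ be a Hamiltonian image of $L$ transverse to $W_0$. The set $W_0\cap W_1$ is finite, so some Hamiltonian image $W_2$ of $L$ avoids it. Put $W_i=W_2$ for $i>2$, and apply Lemma \ref{l:pack}.
\end{proof}

\end{document}
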